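\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,eucal}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{propconstr}[subsection]{Proposition-Construction}

\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\secref}[1]{Sect.~\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\propref}[1]{Proposition~\ref{#1}}
\newcommand{\corref}[1]{Corollary~\ref{#1}}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\ol}{\overline}
\nc{\Fq}{{\mathbb F}_q}
\nc{\Fqb}{\ol{\mathbb F}_q}
\nc{\Ql}{\ol{\mathbb Q}_\ell}
\nc{\BA}{{\mathbb A}}
\nc{\BP}{{\mathbb P}}
\nc{\BT}{{\mathbb T}}
\nc{\CE}{{\mathcal E}}
\nc{\CF}{{\mathcal F}}
\nc{\CG}{{\mathcal G}}
\nc{\CH}{{\mathcal H}}
\nc{\CL}{{\mathcal L}}
\nc{\CO}{{\mathcal O}}
\nc{\CP}{{\mathcal P}}
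\nc{\CV}{{\mathcal V}}
\nc{\fA}{{\mathfrak A}}
\nc{\fH}{{\mathfrak H}}
\nc{\fM}{{\mathfrak M}}
\nc{\fc}{{\mathfrak c}}
\nc{\fg}{{\mathfrak g}}
\nc{\fh}{{\mathfrak h}}
\nc{\fn}{{\mathfrak n}}
\nc{\cG}{{\check G}}
\nc{\LG}{{}^L G}
\nc{\Gr}{\on{Gr}}
\nc{\Bun}{\on{Bun}}
\nc{\Sht}{\on{Sht}}
\nc{\Hk}{\on{Hk}}
\nc{\Fr}{\on{Fr}}
\nc{\Sel}{\on{Sel}}
\nc{\Cl}{\on{Cl}}
\nc{\dto}{\dashrightarrow}

\begin{document}

\title[Fusion and special cycles]{Fusion and special cycles: applications to
central $L$-values over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction}

We pursue two aims. The first is to show that, over a global function
field, a non-zero Gan--Gross--Prasad period forces the central $L$-value
to be non-zero, whatever the rank and the ramification. The second is to
place this implication in a family of statements about special cycles on
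stacks of shtukas, one for each number of legs, and to derive all of them
from the behavior of these cycles under the fusion of two legs.

\ssec{}

We begin with periods. Let $F$ be the function field of a curve $X$ over
$\Fq$. Let $W\subset V$ be non-degenerate spaces of dimensions $n$ and
$n+1$, either Hermitian for a separable quadratic field extension $F'/F$,
or quadratic. (In the quadratic case $q$ is odd, $n\geq 2$, and $W$ is not
a hyperbolic plane.) Let $G_W$ and $G_V$ be the corresponding unitary or
special orthogonal groups, and embed $H=G_W$ diagonally into
$G=G_W\times G_V$. The period of a cusp form $f$ on $G$ is
$$\CP(f)=\int_{H(F)\backslash H(\BA)} f(h)\,dh.$$

By \cite{VL} and \cite{LL}, a cuspidal representation $\pi$ of $G(\BA)$ has
a transfer $\Pi_W\boxtimes\Pi_V$ to a product of general linear groups. One
says that $\pi$ has a {\it generic parameter} if each of $\Pi_W$ and $\Pi_V$
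is an isobaric sum of pairwise distinct self-dual (resp., conjugate
self-dual) cuspidal representations. Gan, Gross and Prasad
\cite[Sect.~24]{GGP} conjectured that $\CP$ is non-zero on such a $\pi$
exactly when $\pi$ carries a non-zero $H(\BA)$-invariant functional and
$L(\frac12,\Pi_W\times\Pi_V)\neq 0$. We prove that the condition on the
$L$-value is necessary.

\begin{thm} \label{GGP}
Let $\pi$ be a cuspidal representation of $G(\BA)$ with a generic parameter.
If $\CP$ is non-zero on $\pi$, then $L(\frac12,\Pi_W\times\Pi_V)\neq 0$.
\end{thm}

Over number fields this implication is due to Ginzburg--Jiang--Rallis and
Jiang--Zhang, see \cite{JZ}, and for unitary groups the whole conjecture is
known \cite{BLZZ,BCZ}. These proofs use the endoscopic classification or a
comparison of relative trace formulas. Over function fields the implication
was known, as far as we are aware, only in low rank, for instance through
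Waldspurger's formula \cite{CW}.

Our proof is geometric and is not tied to classical groups. It also gives
the corresponding implications, over function fields, for the periods of
Guo--Jacquet \cite{Guo} and for the period on $GSp_6\times GSp_4$ of
Wan--Zhang \cite{WZ}.

\ssec{}

We now turn to cycles. In each of these examples there is a symplectic
representation $S$ of $\LG$, whose $L$-function is the one in question. For
each $r$ there is a stack $\Sht^r_G$ of shtukas with $r$ legs attached to
$S$, and the shtukas for $H$ define a cycle of the middle dimension in it.
For $r=0$ this cycle is the period.

Let $\sigma$ be an elliptic Langlands parameter, and let $S_\sigma$ be the
resulting local system on an open part $j:U\hookrightarrow X$. The space
$Q=H^1(\ol X,j_*S_\sigma)$ is quadratic, and $\Phi=q^{-1/2}\Fr$ is an
orthogonal operator on it. The fixed space $\Sel_\sigma=Q^\Phi$ is the Selmer
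group. The restriction of the $r$-th cycle to the $\sigma$-part of the
cuspidal cohomology gives tensors $\fc_r^\sigma(a)\in Q^{\otimes r}$, where
$a$ runs over a multiplicity space that does not depend on $r$.

Our main result, \thmref{main}, is a formula
\begin{equation} \label{main formula}
\fc^\sigma_r(a)=\kappa(a)\cdot\zeta_r,
\end{equation}
in which {\it the scalar $\kappa(a)$ is independent of $r$}, and the tensors
$\zeta_r$ depend only on $(Q,\Phi)$. The first non-zero $\zeta_r$ occurs for
$r=\dim\Sel_\sigma$ and spans the determinant of $\Sel_\sigma$. The square
of $\zeta_r$ is the $r$-th central derivative of the normalized
$L$-function.

Thus a non-zero cycle with $r$ legs bounds the Selmer rank by $r$, with
equality for the first such cycle. This is a theorem of Kolyvagin type in
arbitrary rank, and \thmref{GGP} is its case $r=0$. Moreover, when the
central value is non-zero, \eqref{main formula} expresses all the cycles
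through the period.

\ssec{}

The link between shtukas and higher derivatives was discovered by Yun and
Zhang \cite{YZ1,YZ2}, for $PGL_2$ with at most Iwahori level. Its relation
to Selmer groups in that case is discussed in \cite{Yu1}.

Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} predicted that geometric
periods carry an action of an algebra of ``$L$-observables'', which in our
situation is the Clifford algebra of $Q$. Liu and Wang \cite{LW} constructed
such an action on the period of a Hecke eigensheaf, and extracted higher
derivatives from it by taking a Frobenius trace; see also \cite{W1,W2} for
the passage to cycles. The use of a Clifford algebra, and the way it produces
derivatives, come from these works. They concern split groups in the
everywhere unramified setting, and they take an eigensheaf as input.

What is new here is that we prove the Clifford relation directly for the
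cycle classes, at any level and for non-split groups. Together with the
partial Frobenius, it determines these classes up to one scalar. No
eigensheaf is needed.

\ssec{}

The idea of reducing to the vacuum case comes from the paper \cite{FG} of Frenkel and Gaitsgory on
Kac-Moody modules at the critical level. They start from a statement about
the vacuum module, and carry it over to modules with a level structure by
fusion. A three-term identity compares the two orders of performing two Hecke
modifications with their collision along the diagonal. A pairing between dual
representations then shows that the map so obtained is invertible.

Our steps are loosely analogous. The vacuum computation is a Picard--Lefschetz
formula on the Beilinson-Drinfeld Grassmannian (\propref{vacuum}). Carried
over to shtukas, it becomes a three-term identity for special cycles
(\thmref{fusion}). For two legs, it combines with the partial Frobenius to give
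\begin{equation} \label{Green}
\fc_2^\sigma(f)\bigl((1-\Phi)v\otimes w\bigr)=\langle v,w\rangle\cdot\CP(f),
\qquad v,w\in Q.
\end{equation}
Since the pairing is non-degenerate, $\CP(f)\neq0$ forces $1-\Phi$ to be
invertible.

\ssec{}

We do not compute $\kappa$, and we do not prove the converse of
\thmref{GGP}, which amounts to its non-vanishing. The subgroup $H$ is always
reductive, so Bessel periods of higher corank are not covered. In our
examples only even $r$ contribute.

\medskip

The paper has two parts. Part I contains the global arguments. We state
\thmref{main} in \secref{sect 1}, formulate the relations between the cycles
in \secref{sect 2}, and deduce the theorem in \secref{sect 3}. The examples,
including \thmref{GGP}, occupy \secref{sect 4}. Part II proves the three-term
identity, for the vacuum in \secref{sect 5} and for shtukas in
\secref{sect 6}. The linear algebra is in the appendix, \secref{app}.

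\vspace*{10mm}

\centerline{\bf {\large Part I: Special cycles and $L$-functions}}

\section{Special cycles on stacks of shtukas} \label{sect 1}

\ssec{Conventions}

The curve $X$ is smooth, projective and geometrically connected. We fix a
prime $\ell\nmid q$ and an isomorphism $\Ql\simeq{\mathbb C}$. A bar denotes
base change to $\Fqb$. All cohomology is taken over $\Fqb$, with coefficients
in $\Ql$. We trivialize Tate twists and write out the powers of $q$. Frobenius
elements are geometric.

From now on $H\subset G$ is any pair of connected reductive groups over $F$
with the following properties. The center of $G$ contains no non-trivial split
torus, both groups satisfy the Hasse principle, and over $F^{sep}$ the pair is
the base change of a pair defined over $\Fqb$.

\ssec{Cocharacters of excess one} \label{excess}

For a cocharacter $\nu$ of $H$ over $F^{sep}$, let $d_G(\nu)$ be the sum of the
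positive weights of $\nu$ on $\fg$. This is the dimension of the orbit
$\Gr_G^\nu$ in the affine Grassmannian. Define $d_H(\nu)$ likewise, and set
$$e(\nu)=d_G(\nu)-2d_H(\nu).$$

Suppose that $\mu$ is minuscule for $G$, i.e., that its weights on $\fg$ lie
in $\{0,\pm1\}$. Then $\Gr^\mu_H\subset\Gr^\mu_G$ are flag varieties. Let
$N_\mu$ be the normal bundle, and let $V^\mu=H^\bullet(\Gr_G^\mu)$ be the
corresponding irreducible representation of $\cG$. Put
$$\beta_\mu=\int_{\Gr_H^\mu}c_{d_H(\mu)}(N_\mu),\qquad
b_\mu=(-1)^{d_H(\mu)}\,\frac{2\beta_\mu}{\dim V^\mu}.$$
We write $\mu^*$ for the class of $-\mu$. Passing to $\mu^*$ negates all the
weights at the torus fixed points, so Bott's residue formula gives
$\beta_{\mu^*}=\beta_\mu$.

We fix a finite set $\fM$ of $H$-conjugacy classes of cocharacters, stable
under the Galois group and under $\mu\mapsto\mu^*$, such that:

\smallskip

\noindent(A) every $\mu\in\fM$ is minuscule for $G$, and $e(\mu)=1$;

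\smallskip

\noindent(B) if $\mu_1,\mu_2$ are commuting representatives of classes in $\fM$
and $\mu_1+\mu_2\neq0$, then $e(\mu_1+\mu_2)>0$;

\smallskip

\noindent(C) $\beta_\mu\neq0$ for every $\mu\in\fM$.

\smallskip

By the geometric Satake equivalence, $S=\bigoplus_{\mu\in\fM}V^\mu$ is a
representation of $\LG$; the Galois group permutes the highest weight vectors.
The stalk at the origin of the convolution of the constant sheaves on
$\Gr_G^\mu$ and $\Gr_G^{\mu^*}$ is the cohomology of a flag variety. Integration
over this variety, multiplied by $-b_\mu$, defines a non-zero invariant pairing
of $V^\mu$ with $V^{\mu^*}$. The sum of these pairings is a non-degenerate
$\LG$-invariant form
$$\omega:S\otimes S\to\Ql.$$
We shall see in \secref{proof vacuum} that $\omega$ is alternating.

\ssec{Recollections on shtukas}

Choose smooth affine models $\CH\to\CG$ of $H\subset G$ over $X$, each obtained
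from a parahoric model by imposing a full level structure along a divisor. Let
$U^+\subset X$ be a dense open subset over which $\CH\to\CG$ is a closed
embedding of reductive group schemes, constant on a finite \'etale cover. Fix a
closed point $u\in U^+$ and set $U=U^+-u$. The curve $U$ is affine.

We also arrange that $\CG$ acts on a vector bundle $\CV$, for which the
parahoric model of $H$ is a closed subgroup of $GL(\CV)$. (Take a suitable
lattice in a large subrepresentation of $F[G]$, then shrink $U^+$ and deepen the
levels.) These choices can be made so that any given cusp form is invariant
under $K_G=\prod_x\CG(\CO_x)$.

Let $U'\to U$ be the finite \'etale cover corresponding to $\fM$. It has an
involution $x\mapsto x^*$, and $d_G,d_H,b$ are locally constant functions on it.
The stack $\Sht_G^r$ classifies points $x_1,\dots,x_r\in U'$ and chains of
$\CG$-bundles
$$\CE_0\overset{x_1}\dto\CE_1\overset{x_2}\dto\cdots
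\overset{x_r}\dto\CE_r\simeq{}^\tau\CE_0.$$
Here $\tau$ is the Frobenius pull-back, and $x_j$ prescribes both the position
and the type of the $j$-th modification. This is a smooth separated
Deligne-Mumford stack, locally of finite type, see \cite[Sects.~2 and 12]{VL}.
We define $\Sht^r_H$ in the same way. By (A), over each component of $(U')^r$,
$$\dim\Sht_H^r=k:=\sum_j(d_H(x_j)+1),\qquad\dim\Sht_G^r=2k.$$

By a theorem of Breutmann \cite{Br}, see also \cite{Yu2}, a closed embedding of a
parahoric group scheme into $GL(\CV)$ induces a finite morphism of stacks of
shtukas. Forgetting the level is finite \'etale. Hence $\Sht^r_H$ is finite over
a stack of shtukas for $GL(\CV)$, and so the morphism $\Sht_H^r\to\Sht_G^r$ is
proper. Restriction followed by integration defines the {\it special cycle}
$$\fc_r:M_r:=H_c^{2k}(\Sht_G^r)\to\Ql.$$
The space $M_0$ consists of compactly supported functions on
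$G(F)\backslash G(\BA)/K_G$, and $\fc_0=\CP$ for a suitable Haar measure.

\ssec{Recollections on cohomology} \label{recol}

Let $\CF_r$ be the direct image with compact supports of the constant sheaf
under $\Sht^r_G\to U^r$, shifted by $\sum d_G(x_j)$. Thus
$M_r=H^r_c(\ol U{}^r,\CF_r)$. This is the complex attached in \cite{VL} to the
representation $S^{\boxtimes r}$. We denote its cohomology sheaves by
$\CF_r^b$. Let $\BT$ be the spherical Hecke algebra at $u$, and let
$\chi_u\in\BT[t]$ be the characteristic polynomial of the Satake parameter
acting on $S$. We shall use four results.

\medskip

\noindent(H1) (\cite[Sects.~4, 5 and 12]{VL}.) The complex $\CF_r$ carries
commuting partial Frobenius morphisms $F_1,\dots,F_r$, an action of the
symmetric group that permutes them, and an action of $\BT$ that commutes with
both. The form $\omega$ defines an annihilation morphism from
$\CF_r|_{x_i=x_{i+1}}$ to $\CF_{r-2}\boxtimes\Ql$. It commutes with $\BT$ and
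with the partial Frobenius morphisms of the remaining legs.

\medskip

\noindent(H2) (\cite{Xue}.) The sheaves $\CF_r^b$ are ind-lisse. Together with
the $F_j$, they are given by representations of $\on{Weil}(U^+)^r$.

\medskip

\noindent(H3) (\cite[Propositions 6.2 and 7.1, Sect.~12]{VL}.) The element
$\Fr_u$ of each of the $r$ factors satisfies $\chi_u(\Fr_u)=0$ on $\CF_r^b$.

\medskip

By \cite{VL}, the space of $K_G$-invariant cusp forms is a direct sum of Hecke
modules $\fH_\sigma$. They are indexed by semi-simple parameters
$\sigma:\pi_1(U^+)\to\LG(\Ql)$, compatibly with the Satake isomorphism. Under
our assumption on the center, $\sigma$ is called {\it elliptic} if its
centralizer $Z_\sigma$ in $\cG$ is finite.

\medskip

\noindent(H4) (\cite{LZ}.) For an elliptic $\sigma$ there is a
finite-dimensional representation $\fA_\sigma$ of $Z_\sigma$, with
$\fA_\sigma^{Z_\sigma}=\fH_\sigma$, such that the $\sigma$-part of the cuspidal
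cohomology attached to a representation $R$ of $(\LG)^r$ is
$(\fA_\sigma\otimes R_\sigma)^{Z_\sigma}$. This identification is functorial in
$R$ and compatible with fusion. In particular, we have embeddings
\begin{equation} \label{LZ emb}
(\fA_\sigma\otimes S_\sigma^{\boxtimes r})^{Z_\sigma}\hookrightarrow\CF^0_r.
\end{equation}
On the left-hand side, the symmetric group permutes the factors, annihilation is
contraction with $\omega$, and $\BT$ acts through $\sigma(\Fr_u)$.

\ssec{The quadratic space of a parameter} \label{quadratic}

Fix an elliptic $\sigma$. We first note that $S_\sigma$ is pure of weight $0$.
Let $\Gamma$ be the Zariski closure of the image of $\sigma$, and $\Gamma_g$ that
of the geometric fundamental group. The group $\Gamma_g^\circ$ is semi-simple
\cite[1.3.9]{De}, and $\Gamma/\Gamma_g$ is commutative. If $A$ is the connected
center of $\Gamma^\circ$, the connected group $[\Gamma,A]$ lies in the finite
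group $A\cap\Gamma_g$. Hence $A\subset Z_\sigma$, and $A$ is trivial. The
irreducible constituents of $S_\sigma$ therefore have determinants of finite
order, and \cite[Th\'eor\`eme VII.6]{LL} applies.

Set
$$Q_c=H^1_c(\ol U,S_\sigma),\qquad Q=H^1(\ol X,j_*S_\sigma),\qquad
\Phi=q^{-1/2}\Fr.$$
The cup product and $\omega$ define a $\Phi$-invariant symmetric form
$\langle\ ,\ \rangle$ on $Q_c$, and $Q$ is the quotient by its radical. By
\cite[1.8.1 and 3.2.3]{De}, the eigenvalues of $\Phi$ have absolute value $1$ on
$Q$, and absolute value less than $1$ on the radical. We put
$$\Sel_\sigma=Q^\Phi,\qquad
\Lambda_\sigma(s)=q^{s\dim Q/2}\det(1-q^{-s}\Phi\,|\,Q).$$
By purity, $H^0$, $H^2$ and the individual Euler factors contribute no zeros or
poles at the central point. So $\Lambda_\sigma(s)$ and $L(s+\frac12,S_\sigma)$
differ by a factor that is regular and non-zero at $s=0$. In particular,
$L(\frac12,S_\sigma)\neq0$ if and only if $\Sel_\sigma=0$.

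\medskip

By \eqref{LZ emb} and the K\"unneth formula we have a map
$$\gamma_r:M_r^\sigma:=(\fA_\sigma\otimes Q_c^{\otimes r})^{Z_\sigma}\to
H_c^r(\ol U{}^r,\CF_r^0).$$
To evaluate $\fc_r$ on $M_r^\sigma$, we have to lift $\gamma_r$ to $M_r$. Set
$q_u=q^{\deg u}$ and
$$\theta_j=\chi_u\bigl(q_u^{-1}F_j^{\deg u}\bigr),\qquad
\Theta_r=\theta_1\cdots\theta_r.$$

\begin{propconstr} \label{lift} \hfill

\smallskip

\noindent{\em (1)} The operators $\theta_j$ are invertible on $M_r^\sigma$.

\smallskip

\noindent{\em (2)} The Leray spectral sequence has an edge map
$\epsilon_r:M_r\to H_c^r(\ol U{}^r,\CF_r^0)$. Its kernel and cokernel are
annihilated by $\Theta_r^r$.

\smallskip

\noindent{\em (3)} There is a unique map $\lambda_r:M_r^\sigma\to M_r$ that
commutes with $\Theta_r$ and satisfies $\epsilon_r\circ\lambda_r=\gamma_r$.
\end{propconstr}

\begin{proof}
On $M_r^\sigma$ the roots of $\chi_u$ have absolute value $1$, while the
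eigenvalues of $q_u^{-1}F_j^{\deg u}$ have absolute value at most $q_u^{-1/2}$.
This proves (1).

Let $\CL$ be a sheaf of $\BT$-modules on $U^r$ with the properties stated in
(H2) and (H3). We claim that $H_c^a(\ol U{}^r,\CL)$ vanishes for $a<r$, and is
annihilated by $\Theta_r$ for $a>r$. Let $R^i$ be the direct images with compact
supports of $\CL$ along the last factor. As $U$ is affine, only $R^1$ and $R^2$
can be non-zero, and both inherit our hypotheses in the first $r-1$ variables.
The sheaf $R^2$ consists of the coinvariants of the last copy of
$\pi_1(\ol U)$, and $F_r^{\deg u}$ acts on it as $q_u\Fr_u$. By (H3), it is
annihilated by $\theta_r$. The exact sequence
$$H_c^{a-1}(\ol U{}^{r-1},R^1)\to H^a_c(\ol U{}^r,\CL)\to
H_c^{a-2}(\ol U{}^{r-1},R^2)$$
now gives the claim by induction.

Thus the spectral sequence $E_2^{a,b}=H^a_c(\ol U{}^r,\CF_r^b)$ lives in the
columns $r\leq a\leq 2r$, and the last $r$ of them are annihilated by
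$\Theta_r$. This proves (2).

Given $y\in M_r^\sigma$, by (1) and (2) we can choose $m\in M_r$ with
$\epsilon_r(m)=\gamma_r(\Theta_r^{-r}y)$. The element $\lambda_r(y)=\Theta_r^rm$
does not depend on this choice and has the required properties. Uniqueness is a
case of the following remark, which we shall use again:

\smallskip

\noindent$(*)$ {\it A map of $\Ql[\Theta_r]$-modules with values in
$\ker\epsilon_r$ is zero if $\Theta_r$ is invertible on its source.}
\end{proof}

\ssec{Statement of the main theorem}

For $a\in\fA_\sigma$ we define a functional on $Q_c^{\otimes r}$ by
$$\fc_r^\sigma(a)(y)=\fc_r\Bigl(\lambda_r\Bigl(\frac1{|Z_\sigma|}
\sum_{g\in Z_\sigma}ga\otimes gy\Bigr)\Bigr).$$
For $f\in\fH_\sigma$ we have $\fc^\sigma_0(f)=\CP(f)$. Let $(\ ,\ )$ be the form
on $Q^{\otimes r}$ induced by $\langle\ ,\ \rangle$. We use it to identify
$Q^{\otimes r}$ with its dual.

\begin{thm} \label{main}
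Assume {\em (A), (B)} and {\em (C)}. Let $\sigma$ be elliptic, and put
$\rho=\dim\Sel_\sigma$. There exist tensors $\zeta_r\in Q^{\otimes r}$, $r\geq0$,
depending only on $(Q,\Phi)$, and a linear functional $\kappa$ on $\fA_\sigma$,
with the following properties.

\smallskip

\noindent{\em (1)} For all $r$ and $a$, the functional $\fc_r^\sigma(a)$ factors
through $Q^{\otimes r}$ and equals $\kappa(a)\cdot\zeta_r$.

\smallskip

\noindent{\em (2)} We have $\zeta_r=0$ unless $r\geq\rho$ and $r\equiv\rho\bmod 2$.
The tensor $\zeta_\rho$ is a non-zero element of the line
$\bigwedge^\rho\Sel_\sigma$.

\smallskip

\noindent{\em (3)} For all $r$ we have
$(\zeta_r,\zeta_r)=(\log q)^{-r}\Lambda_\sigma^{(r)}(0)$.
\end{thm}

The next statements are immediate consequences.

\begin{cor} \label{consequences} \hfill

\smallskip

\noindent{\em (1)} If $\CP$ is non-zero on $\fH_\sigma$, then
$L(\frac12,S_\sigma)\neq0$.

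\smallskip

\noindent{\em (2)} If $\fc_r^\sigma(a)\neq0$ for some $r$, then the least such $r$
equals $\dim\Sel_\sigma$, and for this $r$ the tensor $\fc_r^\sigma(a)$ spans
$\bigwedge^r\Sel_\sigma$.

\smallskip

\noindent{\em (3)} For $f,f'\in\fH_\sigma$ and all $r$,
$$\Lambda_\sigma(0)\cdot\bigl(\fc_r^\sigma(f),\fc_r^\sigma(f')\bigr)=
(\log q)^{-r}\Lambda_\sigma^{(r)}(0)\cdot\CP(f)\,\CP(f').$$
\end{cor}

\section{Interpretation of the special cycles as a trace} \label{sect 2}

We shall prove \thmref{main} by showing that the functionals $\fc_r^\sigma(a)$,
taken together, form a twisted trace on a Clifford algebra. This requires two
relations between the cycles. To state them, we recall the geometry behind (H1).

\ssec{Three operators} \label{operators}

For $1\leq i<r$, let $\Sht_G^{r,i}$ be the stack over $(U')^r$ in which the $i$-th
and the $(i+1)$-st modifications are merged into one, so that $\CE_i$ is
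forgotten. There are two morphisms
$$p,p':\Sht_G^r\to\Sht_G^{r,i}.$$
Both forget $\CE_i$, and $p'$ also exchanges the labels of $x_i$ and $x_{i+1}$.
They are proper and small, and they are isomorphisms where $x_i$ and $x_{i+1}$
have different images in $U$. The identity over this locus extends uniquely to
an isomorphism
\begin{equation} \label{flop}
p_*\Ql\simeq p'_*\Ql.
\end{equation}
The resulting automorphism $s_i$ of $M_r$ is the action of the transposition
$(i,i+1)$. No sign intervenes here. Indeed, the commutativity constraint of the
Satake category is normalized so that global cohomology is a tensor functor to
ordinary vector spaces, and our unshifted constant sheaves have cohomology only
in even degrees on the flag varieties.

\medskip

Let $\Sigma_i\subset\Sht_G^r$ be the locus where $x_{i+1}=x_i^*$ and
$\CE_{i-1}\dto\CE_{i+1}$ is an isomorphism. It is a bundle of flag varieties over
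$\Sht_G^{r-2}\times U'$. We define
$$a_i:M_r\to M_{r-2}$$
by restricting to $\Sigma_i$, multiplying by $-b(x_i)$, and integrating along the
fibers of $\Sigma_i\to\Sht_G^{r-2}$. By the definition of $\omega$, this is the
restriction to the diagonal, followed by annihilation and by integration over $U$.

\medskip

Finally, let $\varrho$ be the endomorphism of $\Sht_G^r$, or of $\Sht_H^r$, that
sends a shtuka to
$$\CE_1\overset{x_2}\dto\cdots\overset{x_r}\dto\CE_r\simeq{}^\tau\CE_0
\overset{\Fr(x_1)}\dto{}^\tau\CE_1.$$
Put $\Omega=q^{-d_H(x_1)-1}\varrho^*$. By the definition of $F_1$, the operator
$q^{-d_G(x_1)/2}\varrho^*$ is a cyclic permutation of the legs followed by $F_1$.
By (A), $\Omega$ is the same permutation followed by $q^{-1/2}F_1$. This is where
the central point comes from.

\begin{prop} \label{rotation}
We have $\fc_r\circ\Omega=\fc_r$.
\end{prop}

\begin{proof}
Since $\varrho$ commutes with $\Sht^r_H\to\Sht_G^r$, it suffices to show that on
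$\Sht_H^r$ it is finite and flat of degree $q^{d_H(x_1)+1}$. Let $\Hk$ be the stack
of single modifications $\CE_0\dto\CE_1$ of $\CH$-bundles with a leg $x_1\in U'$.
The morphism $\Hk\to\Bun_\CH$ given by $\CE_1$ is schematic and smooth of relative
dimension $d_H(x_1)+1$.

To lift a shtuka $(\CE'_\bullet)$ through $\varrho$ is to give a point of $\Hk$
over $\CE'_0$ whose Frobenius pull-back is $\CE'_{r-1}\dto\CE'_r$. So $\varrho$ is a
base change of the relative Frobenius morphism of $\Hk\to\Bun_\CH$, which has the
required degree.
\end{proof}

The second relation is the main geometric result of the paper. Its proof
occupies Part II.

\begin{thm} \label{fusion}
For $1\leq i<r$ we have $\fc_r-\fc_r\circ s_i=\fc_{r-2}\circ a_i$.
\end{thm}

\ssec{Twisted traces}

Let $Q$ be any finite-dimensional space with a symmetric form, and $\Phi$ an
automorphism that preserves the form. Let $\Cl(Q)$ be the Clifford superalgebra,
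with the relations $vw+wv=\langle v,w\rangle$. By a {\it $\Phi$-trace} we mean a
linear functional $c$ on $\Cl(Q)$ such that
\begin{equation} \label{trace}
c(xv)=(-1)^{|x|}\,c(\Phi(v)x)
\end{equation}
for $v\in Q$ and homogeneous $x\in\Cl(Q)$. Its $r$-th component is the functional
$c_r(v_1\otimes\cdots\otimes v_r)=c(v_1\cdots v_r)$. The following is proved in
the appendix.

\begin{prop} \label{Clifford}
Assume that the form is non-degenerate. Put $m=\dim Q$ and $\rho=\dim Q^\Phi$. The
space of $\Phi$-traces is one-dimensional. It has a generator $\zeta$ such that:

\smallskip

\noindent{\em (1)} $\zeta_r=0$ unless $r\geq\rho$ and $r\equiv\rho\bmod 2$, and
$\zeta_\rho$ spans $\bigwedge^\rho Q^\Phi$;

\smallskip

\noindent{\em (2)} for all $r$,
$$(\zeta_r,\zeta_r)=(\log q)^{-r}\frac{d^r}{ds^r}\Big|_{s=0}
\Bigl(q^{ms/2}\det(1-q^{-s}\Phi)\Bigr).$$
\end{prop}

\section{Proof of \thmref{main}} \label{sect 3}

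We first compute the operators of \secref{operators} on the $\sigma$-part. In the
next lemma we suppress the factor $\fA_\sigma$, on which they act trivially.

\begin{lem} \label{on sigma part}
The maps $\lambda_r$ intertwine $s_i$, $a_i$ and $\Omega$ with the maps that send
$v_1\otimes\cdots\otimes v_r$ to
\begin{gather*}
-\,v_1\otimes\cdots\otimes v_{i+1}\otimes v_i\otimes\cdots\otimes v_r,\\
\langle v_i,v_{i+1}\rangle\cdot v_1\otimes\cdots\otimes v_{i-1}\otimes v_{i+2}
\otimes\cdots\otimes v_r,\\
(-1)^{r-1}\,\Phi(v_r)\otimes v_1\otimes\cdots\otimes v_{r-1},
\end{gather*}
respectively.
\end{lem}

\begin{proof}
With $\gamma_r$ in place of $\lambda_r$ this follows from (H4) and the K\"unneth
formula. The signs appear because $Q_c$ lies in degree $1$.

The three operators are compatible with the edge maps. Indeed, by the vanishing
shown in the proof of Proposition-Construction~\ref{lift}, we have
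$M_r=H_c^r(\ol U{}^r,\tau^{\leq0}\CF_r)$, and $\epsilon_r$ is induced by
$\tau^{\leq0}\CF_r\to\CF_r^0$. The latter morphism is functorial in the complex and
commutes with restriction to a diagonal.

So in each case the difference of the two maps to be compared takes values in
the kernel of an edge map. The operators $s_i$ and $\Omega$ commute with
$\Theta_r$. The operator $a_i$ intertwines $\prod_{j\neq i,i+1}\theta_j$ with
$\Theta_{r-2}$. Since all the $\theta_j$ are invertible on $M_r^\sigma$, the
difference vanishes by $(*)$.
\end{proof}

\ssec{End of the proof}

Fix $a\in\fA_\sigma$, and let $c$ be the functional on the tensor algebra of $Q_c$
with the components $\fc_r^\sigma(a)$. The maps of \lemref{on sigma part} commute
with averaging over $Z_\sigma$. Therefore \thmref{fusion} says that
$$c(x\,vw\,y)+c(x\,wv\,y)=\langle v,w\rangle\,c(xy)$$
for $v,w\in Q_c$ and all tensors $x,y$. Thus $c$ descends to $\Cl(Q_c)$. In the
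same way, \propref{rotation} says that $c$ is a $\Phi$-trace.

Let $v$ lie in the radical of $Q_c$. Then $v$ supercommutes with all of $\Cl(Q_c)$,
and \eqref{trace} gives $c\bigl((1-\Phi)(v)\,x\bigr)=0$ for every $x$. By
\secref{quadratic}, $1-\Phi$ is invertible on the radical. Hence $c$ vanishes on
the ideal generated by the radical, and is a $\Phi$-trace on $\Cl(Q)$.

By \propref{Clifford}, $c=\kappa(a)\cdot\zeta$ for a unique scalar $\kappa(a)$, which
depends linearly on $a$. This is point (1) of the theorem. Points (2) and (3) are
the properties of $\zeta$ listed in \propref{Clifford}. \qed

\section{Examples} \label{sect 4}

All the groups below become inner forms of split groups over an extension of
degree at most $2$, so they satisfy the Hasse principle. Note that $e(\nu)$ is the
sum of the positive weights of $\nu$ on $\fg/\fh$ minus the same sum for $\fh$.

\ssec{Orthogonal and unitary groups}

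Let $H\subset G$ be as in the introduction. As a representation of $H$ over
$F^{sep}$, the space $\fg/\fh$ is $\fh\oplus W$ in the orthogonal case, and
$\fh\oplus W\oplus W^*\oplus 1$ in the unitary case. In both cases, in the standard
coordinates,
$$e(\nu)=\sum_i|\nu_i|.$$
Let $\fM$ consist of the classes of $\pm(1,0,\dots,0)$. Conditions (A) and (B) are
then clear.

In the orthogonal case with $n\geq3$, the variety $\Gr_H^\mu$ is the quadric in
$\BP(W)$, embedded diagonally into its product with the quadric in $\BP(V)$. The
bundle $N_\mu$ is the restriction of the tangent bundle of the second quadric. So
$\beta_\mu$ is twice the coefficient of $t^{n-2}$ in $(1+t)^{n+1}/(1+2t)$, that is,
$\beta_\mu=\lfloor n^2/2\rfloor$. For $n=2$, $\Gr_H^\mu$ is a point and $\beta_\mu=1$.

In the unitary case we have $\BP^{n-1}\subset\BP^{n-1}\times\BP^n$, the bundle $N_\mu$
is the restriction of $T\BP^n$, and $\beta_\mu=\binom{n+1}2$. This proves (C); in fact
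$b_\mu=\pm1$ in all cases.

The representation $S$ is the tensor product of the two standard representations,
induced from $F'$ to $F$ in the unitary case.

\ssec{Proof of \thmref{GGP}}

Choose $f\in\pi$ with $\CP(f)\neq0$, and a level that fixes $f$. The components of
$f$ lie in spaces $\fH_\sigma$ for which $\sigma$ has the Satake parameters of $\pi$ at
almost all places. The period is non-zero on one of these spaces.

By the Chebotarev theorem, the two standard representations of this $\sigma$
correspond to $\Pi_W$ and $\Pi_V$. Their irreducible constituents are pairwise
distinct and (conjugate) self-dual, so an element of $Z_\sigma$ acts on each of them
by a sign. Hence $\sigma$ is elliptic. Since
$L(s,S_\sigma)=L(s,\Pi_W\times\Pi_V)$, we conclude by \corref{consequences}(1). \qed

\ssec{A period of Wan and Zhang}

Let $G=PGSp_6\times PGSp_4$ and $H=G(Sp_4\times Sp_2)/{\mathbb G}_m$. For a cocharacter
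$\nu=(\nu_1,\nu_2;\nu_3)$ of $H$ we find
$$e(\nu)=2\max(|\nu_1|,|\nu_3|)+2\max(|\nu_2|,|\nu_3|)-2|\nu_3|,$$
which is positive for $\nu\neq0$. Let $\fM$ be the class of
$\mu=(\frac12,\frac12;\frac12)$. Then (A) and (B) hold, and
$S=\on{Spin}_7\otimes\on{Spin}_5$.

Here $\Gr_H^\mu=Y\times\BP^1$, where $Y$ is the three-dimensional quadric. In
$K$-theory, $N_\mu=TY+R\boxtimes\CO(1)$, where $R$ has rank $2$ and $c_1(R)$ is the
hyperplane class. Hence
$$\beta_\mu=\int_Y\bigl(2c_3(TY)+c_1(R)\,c_2(TY)\bigr)=16.$$
So \thmref{main} applies. In particular, for an elliptic $\sigma$, a non-zero
$H$-period on $\fH_\sigma$ implies that
$L(\frac12,\sigma,\on{Spin}_7\otimes\on{Spin}_5)\neq0$.

\ssec{A variant: the Guo--Jacquet period}

For \corref{consequences}(1) only a part of (B) is needed. Let $\fM_0\subset\fM$ be a
Galois-stable subset, and let $S_0\subset S$ be the corresponding summand. Assume (A)
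and (C), and assume (B) only for $\mu_1\in\fM_0$ and $\mu_2\in\fM_0^*$.

The proof of \thmref{fusion} treats each component of $(U')^r$ separately. So the
theorem holds for $r=2$ over the components that correspond to
$\fM_0\times\fM_0^*$. Together with \propref{rotation} and \lemref{on sigma part}, it
gives \eqref{Green} for $v\in H^1_c(\ol U,S_{0,\sigma})$ and
$w\in H_c^1(\ol U,S^*_{0,\sigma})$. A $\Phi$-fixed vector of $Q$ lifts to a $\Phi$-fixed
vector of $Q_c$, because $1-\Phi$ is invertible on the radical. It follows that a
non-zero period on $\fH_\sigma$ implies $L(\frac12,S_{0,\sigma})\neq0$.

Now let $A$ be a central simple algebra of degree $2n$ that contains $F'$. Let
$G=A^\times/{\mathbb G}_m$, and let $H$ be the image of the centralizer of $F'$.
Geometrically, $H$ is the image of $GL_n\times GL_n$ in $PGL_{2n}$. Let $\fM_0$ consist
of the classes of the coordinate cocharacters $\varepsilon_1$ and $\varepsilon_{n+1}$, and put
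$\fM=\fM_0\cup\fM_0^*$. Then $\Gr_H^\mu\subset\Gr_G^\mu$ is $\BP^{n-1}\subset\BP^{2n-1}$, so
$e(\mu)=1$ and $\beta_\mu=n$. Also $e(\varepsilon_i-\varepsilon_j)=2$ for all $i\neq j$.
Denoting by $\eta$ the quadratic character of $F'/F$, we obtain:

\begin{cor}
If $\sigma$ is irreducible and the $H$-period is non-zero on $\fH_\sigma$, then
$L(\frac12,\sigma)\,L(\frac12,\sigma\otimes\eta)\neq0$.
\end{cor}

\bigskip

\bigskip

\centerline{\bf {\large Part II: Fusion of special cycles}}

\bigskip

It remains to prove \thmref{fusion}, and to check that $\omega$ is alternating. This
part is purely geometric and makes no use of $\sigma$.

\section{Fusion in the vacuum case} \label{sect 5}

\ssec{Two resolutions}

In this section $H\subset G$ are constant groups over $\Fqb$, and $C=\BP^1$. Fix
$\mu_1,\mu_2\in\fM$. Let $Y_G$ be the variety of pairs $(x_1,x_2)\in C^2$ together
with a chain of $G$-bundles
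$$\CE_0\overset{x_1}\dto\CE_1\overset{x_2}\dto\CE_2=\CE^{triv},$$
where the modification at $x_j$ has type $\mu_j$. Let $Y'_G$ be the similar variety in
which the modification at $x_2$ comes first. Both are smooth and projective over
$C^2$. Forgetting $\CE_1$ gives two small resolutions
$$Y_G\overset{p}\longrightarrow Z_G\overset{p'}\longleftarrow Y'_G$$
of one subvariety of the Beilinson-Drinfeld Grassmannian. The same construction for
$H$ gives closed subvarieties $Y_H$, $Y_H'$ and $Z_H$. They have dimension
$k=d_H(\mu_1)+d_H(\mu_2)+2$, and $\dim Y_G=2k$.

As in \eqref{flop}, we have $p_*\Ql\simeq p'_*\Ql$. By proper base change, for any
scheme $A$ of finite type over $Z_G$ this induces an isomorphism of Borel--Moore
homology groups
$$\phi:H^{BM}_\bullet(Y_G\times_{Z_G}A)\simeq H^{BM}_\bullet(Y_G'\times_{Z_G}A).$$
These isomorphisms commute with proper direct images and with smooth inverse images
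in $A$. For $A=Z_G$ the map $\phi$ {\it preserves the intersection form}. Indeed, the
Verdier self-dualities of $p_*\Ql$ and $p'_*\Ql$ agree on a dense open subset, and
therefore agree everywhere.

If $\mu_1=\mu_2^*$, we let $\Sigma\subset Y_G$ be the locus where $x_1=x_2$ and
$\CE_0=\CE_2$. It is isomorphic to $\Gr_G^{\mu_2}\times C$, and by (A) it has dimension
$k$. We define $\Sigma'\subset Y_G'$ in the same way. If $\mu_1\neq\mu_2^*$, we let $\Sigma$
and $\Sigma'$ be empty.

\begin{lem} \label{components}
The complement of $Y_H\cup\Sigma$ in $p^{-1}(Z_H)$ has dimension less than $k$. The same
holds for $Y'_H\cup\Sigma'$ in $(p')^{-1}(Z_H)$.
\end{lem}

\begin{proof}
Off the diagonal of $C^2$, the variety $p^{-1}(Z_H)$ coincides with $Y_H$. Over a point
of the diagonal, $Z_H$ is a union of orbits $\Gr_H^\nu$. By the Bruhat decomposition,
each $\nu$ is a sum of commuting representatives of $\mu_1$ and $\mu_2$. The orbit with
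$\nu=0$ occurs exactly when $\mu_1=\mu_2^*$, and it contributes $\Sigma$.

Let $\nu\neq0$. The convolution morphism for $G$ is semi-small \cite{MV}, so its fibers
over $\Gr_G^\nu$ have dimension at most $\frac12(d_G(\mu_1)+d_G(\mu_2)-d_G(\nu))$. As the
point of the diagonal varies, the preimages of $\Gr_H^\nu$ sweep out a variety of
dimension at most
$$1+d_H(\nu)+\tfrac12\bigl(d_G(\mu_1)+d_G(\mu_2)-d_G(\nu)\bigr)=k-\tfrac12e(\nu).$$
By (B), this is less than $k$.
\end{proof}

\begin{prop} \label{vacuum}
In $H^{BM}_{2k}\bigl((p')^{-1}(Z_H)\bigr)$ we have

\smallskip

\noindent{\em (1)} $\phi[\Sigma]=-[\Sigma']$;

\smallskip

\noindent{\em (2)} $\phi[Y_H]=[Y_H']+b_{\mu_2}\cdot[\Sigma']$.
\end{prop}

\ssec{Two intersection numbers}

Assume that $\mu_1=\mu_2^*$. Write $\mu=\mu_2$, $h=d_H(\mu)$ and $d=d_G(\mu)=2h+1$. We claim
that in $Y_G$
\begin{equation} \label{numbers}
\Sigma\cdot\Sigma=-2\dim V^\mu,\qquad Y_H\cdot\Sigma=2(-1)^h\beta_\mu.
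\end{equation}
Since $\beta_{\mu^*}=\beta_\mu$, the same formulas will then hold in $Y_G'$.

The part of $Y_G$ over the diagonal is a smooth fibration over $\Gr_G^\mu\times C$, by
means of $\CE_1$, and $\Sigma$ is a section of it. If $t$ is a coordinate at $x$, the
vertical tangent space at the point $(t^\mu,x)$ of $\Sigma$ is
$$\on{Ad}(t^\mu)\fg[[t]]\big/\bigl(\on{Ad}(t^\mu)\fg[[t]]\cap\fg[[t]]\bigr)\simeq
t^{-1}\fn_G\simeq\fn_G\otimes T_xC.$$
Here $\fn_G$ is the Lie algebra of the unipotent radical of the stabilizer of $t^\mu$ in
$G$. We use the same symbol for the corresponding homogeneous bundle on $\Gr_G^\mu$. It
has the same class in $K$-theory as the cotangent bundle.

The normal bundle of $\Sigma$ is thus an extension of $TC$ by $\fn_G\boxtimes TC$. Its top
Chern class has degree $\deg(TC)\cdot(-1)^d\dim V^\mu$. As $d$ is odd, we get the first
formula.

The scheme-theoretic intersection $Y_H\cap\Sigma$ is $\Gr_H^\mu\times C$, which is smooth.
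Its normal bundle in $Y_H$ is an extension of $TC$ by $\fn_H\boxtimes TC$. So the excess
bundle is $(\fn_G/\fn_H)\boxtimes TC$, and it has the class of $N_\mu^*\boxtimes TC$. The
bundle $N_\mu$ has rank $h+1$, while its base has dimension $h$. The excess intersection
formula \cite[Sect.~6.3]{Fu} gives
$$Y_H\cdot\Sigma=\int_{\Gr_H^\mu\times C}c_{h+1}(N_\mu^*\boxtimes TC)=
\deg(TC)\int_{\Gr_H^\mu}c_h(N_\mu^*),$$
which is the second formula.

\ssec{Proof of \propref{vacuum}} \label{proof vacuum}

For point (1) we may assume that $\mu_1=\mu_2^*$. The varieties $\Sigma$ and $\Sigma'$ are
the preimages of one and the same curve in $Z_G$. Hence
$\phi[\Sigma]=\varepsilon[\Sigma']$ for a scalar $\varepsilon$. Since $\phi$ comes from an
isomorphism of sheaves, the same scalar relates the classes of the fibers $\Sigma_x$ and
$\Sigma_x'$ over a point $x\in C$. By \eqref{numbers}, $\varepsilon^2=1$.

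To find the sign, take the relative determinant of the modification at $x_2$ in a
faithful representation of $G$. This gives line bundles $\CL$ on $Y_G$ and $\CL'$ on
$Y_G'$, which agree off the diagonal. The cohomology groups of the fibers of $Y_G$ and
$Y_G'$ form local systems on $C^2$. So our isomorphism matches $c_1(\CL)^d$ with
$c_1(\CL')^d$ in every fiber, including the one over $(x,x)$. Therefore
$$\int_{\Sigma_x}c_1(\CL)^d=\varepsilon\int_{\Sigma'_x}c_1(\CL')^d.$$
On $\Sigma_x$ the modification at $x_2$ goes from $\CE_1$ to the trivial bundle, while on
$\Sigma_x'$ it goes from the trivial bundle to $\CE_1$. So one of the two line bundles is
ample and the other is anti-ample. Since $d$ is odd, $\varepsilon=-1$.

\medskip

The commutativity constraint of the Satake category is the restriction of
$p_*\Ql\simeq p_*'\Ql$ to the diagonal. Thus point (1), together with $b_{\mu^*}=b_\mu$,
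shows that $\omega$ is alternating. Condition (B) has not been used so far.

\medskip

We pass to point (2). Off the diagonal, $\phi[Y_H]$ agrees with $[Y_H']$. By
\lemref{components},
$$\phi[Y_H]=[Y_H']+b\cdot[\Sigma']$$
for some scalar $b$. If $\mu_1\neq\mu_2^*$ we are done. Otherwise we intersect with
$\phi[\Sigma]=-[\Sigma']$ and use the fact that $\phi$ is an isometry:
$$Y_H\cdot\Sigma=-\,Y_H'\cdot\Sigma'-b\,\Sigma'\cdot\Sigma'.$$
By \eqref{numbers}, this reads $4(-1)^h\beta_\mu=2b\dim V^\mu$. Hence $b=b_\mu$. \qed

\section{Proof of \thmref{fusion}} \label{sect 6}

\ssec{An identity of cycles}

Let $T=\Sht_H^{r,i}$. It is separated and receives a proper surjection from
$\Sht_H^r$, so it is proper over $\Sht_G^{r,i}$. Let $T_p$ and $T_{p'}$ be its base
changes along the two morphisms $p,p':\Sht_G^r\to\Sht_G^{r,i}$. The isomorphism
\eqref{flop} induces
$$\phi:H^{BM}_\bullet(T_p)\simeq H_\bullet^{BM}(T_{p'}).$$
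Each of the stacks $T_p$ and $T_{p'}$ contains a copy of $\Sht_H^r$. The second one also
contains
$$\Xi=\Sigma_i\underset{\Sht_G^{r-2}}\times\Sht_H^{r-2},$$
which is the preimage of the closed substack $\Sht_H^{r-2}\times U'\subset T$. We claim
that
\begin{equation} \label{cycles}
\phi[\Sht_H^r]=[\Sht_H^r]+b(x_i)\cdot[\Xi].
\end{equation}

Granting this, we push \eqref{cycles} forward along the proper morphism
$T_{p'}\to\Sht_G^r$ and regard the three terms as functionals on $M_r$. The left-hand
side becomes $\fc_r\circ s_i$. The first term on the right becomes $\fc_r$. The second
becomes $-\fc_{r-2}\circ a_i$, because integration along the fibers of
$\Sigma_i\to\Sht_G^{r-2}$ commutes with base change. This is the assertion of the
theorem.

\ssec{Reduction to the vacuum case}

Away from the locus where $x_i$ and $x_{i+1}$ have the same image in $U$, formula
\eqref{cycles} is a tautology. Near this locus we may work \'etale locally on the
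curve. We can then assume that the pair $H\subset G$ is constant, that the two legs have
fixed types $\mu_1,\mu_2\in\fM$, and that the curve is \'etale over $C$.

Let $\widetilde T\to T$ be the space of trivializations of the $H$-bundle $\CE_{i+1}$ on
a large multiple of the divisor $x_i+x_{i+1}$. It is smooth and surjective over $T$. The
modification $\CE_{i-1}\dto\CE_{i+1}$ defines a morphism
$$\widetilde T\to Z_H,$$
which is smooth by the local model theorem \cite[Proposition 2.8 and Sect.~12]{VL}. It
is compatible with the analogous smooth morphism for $G$.

The pull-backs of $T_p$ and $T_{p'}$ to $\widetilde T$ are also the pull-backs of
$p^{-1}(Z_H)$ and $(p')^{-1}(Z_H)$, since in each case we are choosing an intermediate
$G$-bundle. The two copies of $\Sht_H^r$ correspond to $Y_H$ and $Y_H'$, and $\Xi$
corresponds to $\Sigma'$. The isomorphism \eqref{flop} is determined by its restriction
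to a dense open subset of $\Sht_G^{r,i}$. Hence it corresponds to the isomorphism on
$Z_G$, and this remains true after restriction to $\widetilde T$.

By \lemref{components}, $T_{p'}$ has the same dimension as $\Sht_H^r$. So \eqref{cycles}
is an identity in top-degree Borel--Moore homology, that is, an equality of the
multiplicities of irreducible components. It can therefore be checked on $\widetilde T$.
There it is the smooth inverse image of \propref{vacuum}(2). \qed

\section{Appendix: proof of \propref{Clifford}} \label{app}

\ssec{}

We begin with uniqueness. Let $c$ be a non-zero $\Phi$-trace, and let $r$ be the least
integer with $c_r\neq0$. Since $c$ vanishes on shorter products, $c_r$ is alternating.

If $x$ is a product of $r-1$ vectors, \eqref{trace} gives $c(vx)=c(\Phi(v)x)$. So $c_r$
vanishes when one of its arguments lies in $(1-\Phi)Q=(Q^\Phi)^\perp$. In other words,
$c_r\in\bigwedge^rQ^\Phi$.

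Now let $v\in Q^\Phi$ and $x=v_0\cdots v_r$. By \eqref{trace},
$$0=c\bigl(vx-(-1)^{r+1}xv\bigr)=\sum_j(-1)^j\langle v,v_j\rangle\,
c(v_0\cdots\widehat{v_j}\cdots v_r).$$
Thus $v\wedge c_r=0$ for all $v\in Q^\Phi$, which forces $r=\rho$.

It follows that $c\mapsto c_\rho$ embeds the space of $\Phi$-traces into the line
$\bigwedge^\rho Q^\Phi$. The even and the odd parts of a $\Phi$-trace are $\Phi$-traces, so
only the part of parity $\rho$ can be non-zero. This proves (1) for any non-zero
$\Phi$-trace.

\ssec{}

For the existence and for (2) we use a supertrace on the exterior algebra, in the
spirit of \cite{LW}. For $v\in Q$, let $v^+$ and $v^-$ be the exterior multiplication and
the contraction by $v$ on $\bigwedge Q$. The operators
$$\alpha(v)=\frac{v^++v^-}{\sqrt2},\qquad\alpha'(v)=\sqrt{-1}\cdot\frac{v^+-v^-}{\sqrt2}$$
define two supercommuting actions of $\Cl(Q)$, which together generate
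$\on{End}(\bigwedge Q)$. Hence the bilinear form
$$B(x,y)=\on{str}\bigl(\Phi^{-1}\alpha(x)\alpha'(y)\bigr)$$
on $\Cl(Q)$ is non-zero. By the cyclic property of the supertrace, and since
$\alpha(v)\Phi^{-1}=\Phi^{-1}\alpha(\Phi v)$ and likewise for $\alpha'$, it is a $\Phi$-trace
in each variable. By uniqueness, $B(x,y)=\zeta(x)\zeta(y)$ for a non-zero $\Phi$-trace
$\zeta$.

Let $e_1,\dots,e_m$ be an orthonormal basis of $Q$. The operator
$D=\sum_l\alpha(e_l)\alpha'(e_l)$ acts on $\bigwedge^jQ$ by the scalar
$\sqrt{-1}\,(\frac m2-j)$. Expanding $D^r$ and moving all the $\alpha'$ to the right, we get
$$\on{str}(\Phi^{-1}D^r)=(-1)^{r(r-1)/2}(\zeta_r,\zeta_r).$$
Since $\Phi$ is orthogonal, $\Phi$ and $\Phi^{-1}$ have the same trace on $\bigwedge^jQ$.
Hence
$$(\zeta_r,\zeta_r)=(\sqrt{-1})^{\,r^2}\sum_j(-1)^j\Bigl(\frac m2-j\Bigr)^r
\on{Tr}\bigl(\Phi\,|\,{\textstyle\bigwedge^j}Q\bigr).$$
The sum is the right-hand side of (2). The factor in front of it depends only on the
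parity of $r$. Since $\zeta_r=0$ for $r\not\equiv\rho\bmod 2$, we can remove this factor
by rescaling $\zeta$. \qed

\end{document}
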